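\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\sE}{\mathsf E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
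\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\rH}{\mathrm H}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Selmer groups in arbitrary rank]{Twisted triple product and non-self-dual Rankin--Selberg Selmer groups in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho_1$ and $\rho_2$ be mod $p$ Galois representations attached to regular algebraic cuspidal representations over a CM field. We assume that they have large image, but not that they are self-dual in any sense. We prove that the dimension of the first Galois cohomology of $\Hom(\rho_2,\rho_1)$ is at most logarithmic in the level and in the size of the coefficient field. It follows that the $p$-adic Bloch--Kato Selmer group of a twisted triple product motive has dimension $O(\log p)$, whatever the order of vanishing of its $L$-function. The same bound follows for the $p$-Selmer group of every elliptic curve over a CM field. The proof converts $s$ cohomology classes into roughly $2^s$ congruent automorphic forms on a definite unitary group.
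\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ and $A$ an elliptic curve over a real quadratic field. In \cite{Liu}, Y.~Liu studied the rank $8$ motive
\[\mathsf M_{E,A}=\mathsf h^1(E)(1)\otimes\As\mathsf h^1(A)(1).\]
Under mild hypotheses, he determined its Bloch--Kato Selmer group for almost all $p$ when either the central $L$-value or a Hirzebruch--Zagier class is non-zero. Both are expected to vanish once the analytic rank is at least $2$. He points out in \cite[\S1.2]{Liu} that it is not known whether the dimension of the Selmer group is independent of $p$.

In this article we show that the dimension is $O(\log p)$, with no hypothesis on $L$-values or cycles. The argument does not need the tensor product to be automorphic, regular or polarized. It therefore also applies to motives for which no Shimura variety is available, such as elliptic curves over imaginary quadratic fields.

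\subsection{Main results}

For a number field $L$, write $\Gamma_L$ for its absolute Galois group, and $\Gamma_{L,N}$ for the largest quotient unramified at the finite places not dividing $N$.

\subsubsection{Elliptic curves}

\begin{theorem}\label{th:triple}
Suppose that neither $E$ nor $A$ has complex multiplication. There is a constant $C$ such that for all primes $p$,
\[\dim_{\Q_p}\rH^1_f(\Q,(\mathsf M_{E,A})_p)\le C\log p.\]
More generally, let $E_1,E_2,E_3$ be elliptic curves without complex multiplication over a totally real field $L$, with good reduction outside $N$, and let $j\in\Z$. There is a constant $C$ such that for all $p$,
\[\dim_{\F_p}\rH^1\bigl(\Gamma_{L,pN},E_1[p]\otimes E_2[p]\otimes E_3[p](j)\bigr)\le C\log p.\]
\end{theorem}

\begin{theorem}\label{th:curve}
Let $E$ be an elliptic curve over a CM or totally real field $L$. There is a constant $C$ such that for all primes $p$,
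\[\dim_{\F_p}\Sel_p(E/L)\le C\log p.\]
In particular, $\dim_{\F_p}\Sha(E/L)[p]$ and the corank of $\Sha(E/L)[p^\infty]$ are at most $C\log p$.
\end{theorem}

\subsubsection{Rankin--Selberg products}

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$, and let $c\in\Gamma_{F^+}$ be a complex conjugation. Let $k$ be a finite field of characteristic $p$, let $N$ be a positive integer prime to $p$, and let $\omega$ be the mod $p$ cyclotomic character. Consider two representations $\rho_i\colon\Gamma_F\to\GL_{m_i}(k)$, and put $V=\Hom(\rho_2,\rho_1)$.

\begin{assumption}[Group \textbf{R}]\label{as:r}\leavevmode
\begin{description}
\item[(R1)] Each $\rho_i$ is the reduction of the Galois representation attached in \cite{HLTT,Sch15} to a regular algebraic cuspidal representation of $\GL_{m_i}(\A_F)$. Away from $p$, the latter has a non-zero vector fixed by the principal congruence subgroup of level $N$. Its weight and its level at $p$ are arbitrary.
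\item[(R2)] $V$ and $\rho_1\otimes\rho_2^c$ are absolutely irreducible. If $V\simeq V^\vee(\pm1)$, then $m_1\ge2$.
\item[(R3)] Some $z\in\Gamma_F$ acts by scalars on $\rho_1,\rho_2,\rho_1^c,\rho_2^c$, satisfies $\omega(z)\ne1$, and acts on $V$ by a scalar $\zeta\notin\{\pm1,\omega(z)^{\pm1}\}$.
\item[(R4)] $\End(\rho_1)$ is spanned by the images of those $\sigma\in\Gamma_{F(\mu_p)}$ for which $\sigma$ and $c\sigma c$ each have distinct eigenvalues on $\rho_1\oplus\rho_2$.
\item[(R5)] There is $\sigma\in\Gamma_{F^+(\mu_p)}\setminus\Gamma_F$ such that $\sigma^2$ has distinct eigenvalues on $\rho_1\oplus\rho_2$.
\end{description}
\end{assumption}

\begin{theorem}\label{th:main}
There is a constant $C$, depending only on $F$, $m_1$ and $m_2$, with the following property. If $p>C$ and Assumption \ref{as:r} holds, then
\[\dim_k\rH^1(\Gamma_{F,pN},V)\le C\log(|k|N).\]
\end{theorem}

\begin{remark}
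We use the endoscopic classification for unitary groups \cite{Mok,KMSW}. For non-quasi-split groups we need the multiplicity formula only for generic parameters. Our results inherit the dependence of that classification on the weighted fundamental lemma; see \cite{AGIKMS} for a discussion.
\end{remark}

\subsection{Connection with the Bloch--Kato conjecture}

The conjecture of Bloch and Kato \cite{BK} predicts that the first dimension in Theorem \ref{th:triple} is the order of vanishing of $L(s,\mathsf M_{E,A})$ at the center. In particular it should be bounded in $p$. We do not prove boundedness. Our method counts automorphic forms in a space whose dimension is a power of $p$, and this is the source of the logarithm.

In ranks $0$ and $1$, Euler systems give exact results; see \cite{Kol,Liu}, and \cite{LTXZZ} for conjugate self-dual Rankin--Selberg motives. For elliptic curves over $\Q$ of Selmer corank at most $1$ at some prime, independence of $p$ follows from the converse theorem announced in \cite{OAI}.

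In arbitrary rank, descent over the division field gives a bound polynomial in $p$. The closest result we know of in the literature is due to Coates, Liang and Sujatha \cite{CLS1,CLS2}. For an elliptic curve over $\Q$ with complex multiplication, they bound the corank of $\Sha[p^\infty]$ by $(\frac12+\epsilon)p$ at large ordinary primes, using the main conjecture of Iwasawa theory.

\subsection{Analogy with the Taylor--Wiles method}

A set of Taylor--Wiles primes \cite{TW} adds variables to a deformation problem without enlarging its tangent space. The new variables therefore lie in the square of the maximal ideal. If there are $s$ of them, then the patched Hecke algebra has degree at least $2^s$ over the ring that they generate. On the other hand, this degree is at most the dimension of the original space of automorphic forms. We use this inequality as an upper bound for $s$.

Several of our tools are borrowed. Patching with an ultrafilter is due to Scholze \cite{Sch18}, and the language of ultraprimes to Sweeting \cite{Swe}. Patching at a point of characteristic zero, with reducible residual representation, follows Pan \cite{Pan} and Newton--Thorne \cite{NT}. The congruence with supercuspidal forms comes from \cite[\S7]{Sch18} and \cite{FS}. Our treatment of reducible pseudocharacters is that of Bella\"iche--Chenevier \cite{BC}. The pairings in \S\ref{ss:pairings} are analogues of the tame heights of Mazur--Tate \cite{MT}. The deformation problem in \S\ref{ss:family} is close in spirit to the relative deformation theory of \cite{FKP}.

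\subsection{Strategy of proof}

The inequality just described concerns the adjoint representation of a polarized representation, and $V$ is not of that form.

In \S\ref{s2} we enlarge each $\rho_i$ to the reduction of a cuspidal polarized representation $r_i$ of \emph{odd} dimension. Then $V$ is one constituent of the reduction of $\Hom(r_2,r_1)$. In \S\ref{s3} we set up patching.

In \S\ref{s4} we deform $r_1$, allowing ramification at split auxiliary primes, to a representation $r_x$ for which almost all classes in $\rH^1(V)$ lift to characteristic zero. This requires enough primes to make the entries of certain Selmer matrices independent variables.

In \S\ref{s5} we apply the inequality at the point $r_x\oplus r_2$. Split primes cannot detect the off-diagonal part of its adjoint representation. Since both summands have odd dimension, the centralizer of a regular Frobenius at an \emph{inert} prime contains a group $\SO(2)$ that mixes them. These primes supply the variables in the square of the maximal ideal.

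\subsection{Notation and conventions}

\begin{itemize}
\item $\varepsilon$ is the $p$-adic cyclotomic character. For a representation $X$ of $\Gamma_F$, put $X^*=(X^c)^\vee$.
\item $K(N)$ denotes a principal congruence subgroup of level $N$.
\item We fix an isomorphism $\overline\Q_p\simeq\mathbb C$. The coefficient field $\sE$ is a finite extension of $\Q_p$, enlarged when necessary. It has ring of integers $\cO$, uniformizer $\varpi$ and residue field $\kappa\supset k$.
\item The reduction of a $p$-adic representation means its semisimplified reduction.
\item Until \S\ref{ss:application}, Assumption \ref{as:r} is in force. Implied constants depend only on the original field $F$ and on $m_1,m_2$, and $p$ is large in terms of these data. We put $h=\log(|k|N)$ for the original $N$.
\end{itemize}

\section{Automorphic forms on definite unitary groups}\label{s2}

This chapter contains the automorphic input. In \S\ref{ss:auxiliary} we choose a field and some characters. In \S\ref{ss:descent} we state the facts about unitary groups that we need. In \S\ref{ss:blocks} we construct $r_1$ and $r_2$. In \S\ref{ss:inert} we study local components at inert auxiliary primes.

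\subsection{Auxiliary choices}\label{ss:auxiliary}

Write $F_0$ for the field in Theorem \ref{th:main}. We may assume that $N\ge3$ and that $F_0$ is unramified outside $N$. Let $L_0$ be the extension of $F_0(\mu_{p^\infty})$ cut out by the $\rho_i$ and the $\rho_i^c$.

By Linnik's theorem there is a prime $D\equiv-1\pmod{8pN}$ with $\log D=O(h)$. Put $K_0=\Q(\sqrt{-D})$, and from now on let
\[F=F_0K_0.\]
Since $F=F^+K_0=F^+F_0$, the extension $F/F^+$ is unramified at all finite places. It is split above $pN$, and $[F^+:\Q]$ is even.

Put $n_1=2m_1+1$. Let $t\ge0$ be the least integer such that $n_2=2m_2+2t+1$ is prime to $n_1$. Put $n=n_1+n_2$.

Choose $t+3$ distinct primes $\ell\equiv1\pmod{2DpN|k^\times|}$ with $\log\ell=O(h)$. They split in $K_0$. For each of them, choose a character $\Gamma_{K_0}\to\overline\F_p^\times$ that is ramified only at one place above $\ell$ and maps the inertia group there onto $k^\times$. Call these characters $\alpha,\beta_1,\dots,\beta_t,\gamma_1,\gamma_2$, and put $\chi_i=\gamma_i/\gamma_i^c$.

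The field cut out by these characters and their conjugates is Galois over $\Q$ and unramified at the primes dividing $pN$. So it is linearly disjoint from the normal closure of $L_0$. Hence (R2)--(R5) still hold over $F$, and (R1) does too by quadratic base change. For the same reason:
\begin{equation}\label{eq:independent}
\parbox{0.85\textwidth}{\itshape Any element of $\Gamma_F$ can be modified, without changing its action on $L_0$, so that $\alpha,\alpha^c,\beta_j,\beta_j^c,\chi_1,\chi_2$ take arbitrary prescribed values in $k^\times$.}
\end{equation}

We multiply $N$ by the primes $\ell$, and let $S$ be the set of places of $F^+$ dividing $pN$. All of them split in $F$, and $\log N$ and $|S|$ are $O(h)$. Since restriction to $F$ is injective, it suffices to show that
\[r:=\dim\rH^1(\Gamma_{F,pN},V)=O(h).\]

\begin{notation}
Put $W_i=\rho_i\otimes\alpha$, and
\[\cY=\{W_1,\chi_1,W_1^*\},\qquad
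\cX=\{W_2,\beta_1,\dots,\beta_t,\chi_2,\beta_1^*,\dots,\beta_t^*,W_2^*\}.\]
Let $\bar\rho$ be the direct sum of all members of $\cY$ and $\cX$. It has dimension $n$, and $V=\Hom(W_2,W_1)$.
\end{notation}

The modifications of the identity in \eqref{eq:independent} act on each of these representations through a character of $(k^\times)^{2t+4}$, which we call its \emph{label}. The only equal labels are those of $W_1,W_2$ and those of $W_1^*,W_2^*$. Together with (R3), this shows that $\bar\rho$ is multiplicity free and has no pair of constituents $X,X(1)$.

\begin{definition}
Let $\sigma\in\Gamma_{F^+}$ fix $\mu_{p^\infty}$. We say that $\sigma$ is
\begin{itemize}
\item \emph{split admissible} if $\sigma\in\Gamma_F$ and $\bar\rho(\sigma)$ has $n$ distinct eigenvalues;
\item \emph{inert admissible} if $\sigma\notin\Gamma_F$, the eigenvalue $1$ of $\bar\rho(\sigma^2)$ has multiplicity two, and all other eigenvalues are simple and different from $-1$.
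\end{itemize}
\end{definition}

Both kinds exist. The elements in (R4) and (R5) may be replaced by their prime-to-$p$ parts, which fix $\mu_{p^\infty}$. An element as in (R4) becomes split admissible after a general modification \eqref{eq:independent}. For $\sigma$ as in (R5), we have $\chi_i(\sigma^2)=1$, and the eigenvalues of $\sigma^2$ on $X$ and on $X^*$ are mutually inverse. Multiplying $\sigma$ by a modification of the identity scales $\alpha(\sigma^2)$ and the $\beta_j(\sigma^2)$ by arbitrary elements of $k^\times$. A general choice is inert admissible.

\subsection{Polarized representations and descent}\label{ss:descent}

Let $\cG_m=\GL_m\rtimes\{1,\jmath\}$, where $\jmath$ acts by inverse transpose. A \emph{polarized representation} is a homomorphism $\Gamma_{F^+}\to\cG_m$ under which the inverse image of $\GL_m$ is $\Gamma_F$. It amounts to a representation $\rho$ of $\Gamma_F$ with a symmetric isomorphism $\rho\simeq\rho^*$, and we use the same letter for both.

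We need two kinds of algebraic Hecke characters of conductor dividing $p$. They exist because $F/F^+$ is unramified at finite places and no root of unity other than $1$ is congruent to $1$ modulo $p$.
\begin{itemize}
\item We fix one whose infinity type is a CM type and whose Galois character $\mu$ satisfies $\mu\mu^c=\varepsilon$.
\item There are characters with $\theta\theta^c=1$ of any anticyclotomic infinity type. Dividing by a Teichm\"uller lift, we may take $\theta\equiv1\pmod\varpi$. We call these \emph{weight shifts}.
\end{itemize}

Let $\Pi$ be a regular algebraic conjugate self-dual cuspidal representation of $\GL_m(\A_F)$. Its Galois representation $\rho_\Pi$ satisfies $\rho_\Pi^c\simeq\rho_\Pi^\vee(1-m)$. It is pure, de Rham, and compatible with the local Langlands correspondence at all finite places \cite{Car12,Car14}. By \cite{BC11}, $\rho_\Pi\otimes\mu^{m-1}$ is polarized. We call a polarized representation of this form \emph{cuspidal}.

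Let $G_m$ be the unitary group over $F^+$ of the standard positive definite hermitian form in $m$ variables. By \cite{Mok,KMSW}, an automorphic representation $\pi$ of $G_m$ has a base change to $\GL_m(\A_F)$. It therefore has a semisimple Galois representation $r_\pi$, which we normalize by $\mu^{m-1}$ as above. If the reduction of $r_\pi$ has no pair of constituents $X,X(1)$, then the parameter of $\pi$ is generic. In that case base change is compatible with local base change at every place. This applies to every $\pi$ below.

\begin{lemma}\label{le:descent}
Let $r_1,\dots,r_u$ be cuspidal, of total dimension $m$, and ramified only at places split in $F/F^+$. Suppose that at each embedding of $F$ their Hodge--Tate weights lie in pairwise disjoint intervals. Say that $\bigoplus r_i$ \emph{descends} if it equals $r_\pi$ for an automorphic representation $\pi$ of $G_m$ that is spherical, for the standard lattice, at all inert places.
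\begin{enumerate}
\item If at most one $r_i$ has odd dimension, then $\bigoplus r_i$ descends.
\item If $u=2$ and both dimensions are odd, then descent is governed by a sign that depends only on the dimensions and on the order of the two intervals at each real place. Reversing the order at one real place changes the sign.
\end{enumerate}
\end{lemma}

\begin{proof}
By the multiplicity formula for generic parameters \cite[Theorem 1.7.1]{KMSW}, we need the product of the local characters of the component groups to be trivial. Evaluate it on the element that is $-1$ on $r_i$ and $1$ on the other summands.

A split place contributes $1$. An inert place contributes $(\pm1)^{\dim r_i}$, with a sign that depends only on the place and the Whittaker datum. At a real place, the character of the compact form assigns alternating signs to the ordered weights, and we take the product over the weights of $r_i$.

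If $\dim r_i=2a$, the total is $(-1)^{a[F^+:\Q]}=1$. The product of the totals over all $i$ is $1$, which proves (1). In (2), reversing the order moves an odd number of weights by an odd number of positions.
\end{proof}

\subsection{Two cuspidal representations}\label{ss:blocks}

We use the following statement from Scholze's construction of Galois representations; see \cite[Theorem IV.3.1 and \S V.2]{Sch15}, and compare \cite{HLTT}.

\begin{theorem}[Scholze]\label{th:scholze}
Let $W$ be an irreducible $m$-dimensional representation of $\Gamma_F$ satisfying (R1). There is a cohomological cuspidal representation of the quasi-split unitary group in $2m$ variables, with a $K(N)$-fixed vector away from $p$, whose Galois representation has reduction $W\oplus W^*(1-2m)$.
\end{theorem}

Nothing is asserted about the weight or the level at $p$. We regain control of them by a congruence. For $v\mid p$, let $I_v^+$ be the pro-$p$ Iwahori subgroup of $G_m(F_v^+)\simeq\GL_m(F_v^+)$. Let $\psi_v\colon I_v^+\to\mu_p$ be an affine generic character. Every irreducible representation containing $\psi_v$ is supercuspidal, and its parameter has Swan conductor $1$ \cite[\S9]{GR}. A representation of $G_m$ \emph{has type $\psi$} if it has trivial weight, contains $\psi_v$ for all $v\mid p$, and has a $K(N)$-fixed vector away from $p$.

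\begin{proposition}\label{pr:blocks}
There are automorphic representations of $G_{n_1}$ and $G_{n_2}$ of type $\psi$ whose Galois representations $r_1$ and $r_2$ are cuspidal, with reductions $\bigoplus_{Y\in\cY}Y$ and $\bigoplus_{X\in\cX}X$. The restriction of $\Hom(r_2,r_1)$ to a decomposition group above $p$ is absolutely irreducible.
\end{proposition}

\begin{proof}
Let $W$ be one of $W_1,W_2,\beta_j$. Apply Theorem \ref{th:scholze} to a suitable twist of $W$. After base change and normalization, we get a representation with reduction $W\oplus W^*$. It is cuspidal, since $W$ and $W^*$ have different labels.

Take the direct sum of the representations so obtained for $\cY$, together with the Teichm\"uller lift of $\chi_1$. Do the same for $\cX$ and $\chi_2$. After weight shifts, both sums descend by Lemma \ref{le:descent}(1).

The resulting mod $p$ eigensystems occur in forms of level $K(N)\prod I_v^+$ with values in some finite mod $p$ representation of $\prod I_v^+$. This group is pro-$p$, so they occur with trivial coefficients. That space is the reduction of the space of $\cO$-valued forms of type $\psi$, because $\psi_v\equiv1$ and $K(N)$ acts with trivial stabilizers. So the eigensystems lift to representations of type $\psi$. Their base changes are supercuspidal above $p$, hence cuspidal.

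For the last assertion, it suffices to treat Weil--Deligne representations. That of $r_i$ has all slopes equal to $1/n_i$, so it is irreducible on inertia. As $p\nmid n_i$, its restriction to wild inertia is a sum of $n_i$ distinct characters, permuted cyclically by a tame generator $\tau$. Call them $\vartheta_a$ for $r_1$ and $\vartheta'_b$ for $r_2$.

Suppose that $\vartheta_a/\vartheta_{a'}=\vartheta'_b/\vartheta'_{b'}$. This character $\delta$ is fixed by $\tau^{n_1}$ and $\tau^{n_2}$, hence by $\tau$. Taking the product of its translates gives $\delta^{n_1}=1$, so $\delta=1$. Thus the $n_1n_2$ characters $\vartheta_a/\vartheta'_b$ are distinct. They are permuted transitively by $\tau$, which proves irreducibility.
\end{proof}

We replace $r_2$ by a weight shift of bounded weight for which $r_1\oplus r_2$ descends, as Lemma \ref{le:descent}(2) allows.

\begin{notation}
Consider the spaces of automorphic forms on $G_n$ with the weight of $r_1\oplus r_2$, level $K(p^2N)$ at $S$, and hyperspecial level elsewhere. We allow any choice of hyperspecial subgroups at finitely many places. Let $B$ be the maximum of their dimensions.
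\end{notation}

The weight is bounded, and hyperspecial subgroups at a given place have the same volume. By the mass formula \cite{GHY}, $B$ is at most a bounded power of $pND$. Hence
\begin{equation}\label{eq:mass}
\log B=O(h).
\end{equation}

\subsection{Local components at inert primes}\label{ss:inert}

For a place $q\notin S$ of $F^+$, let $I_q$ be an Iwahori subgroup. Let $\Delta_q$ be the maximal $p$-quotient of its torus over the residue field, and let $I_q^1$ be the kernel of $I_q\to\Delta_q$. Let $\tau_q$ be a generator of tame inertia.

Suppose that $q$ is inert, that its norm is $1$ modulo $p$, and that the square of its Frobenius has the eigenvalue pattern of an inert admissible element. Then $\Delta_q$ is a product of $n/2$ cyclic groups. Let $\delta_1,\dots,\delta_{n/2}$ be their generators corresponding to $\tau_q$. The Weyl group $\cW_q$ permutes and inverts them. There are two conjugacy classes $K_q,K'_q$ of hyperspecial subgroups.

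\begin{lemma}\label{le:inert}
Let $\pi$ be an automorphic representation of $G_n$ such that $r_\pi$ has reduction $\bar\rho$ and $\pi_q^{I_q^1}\ne0$.
\begin{enumerate}
\item The character of $\Delta_q$ on $\pi_q^{I_q^1}$ is $\cW_q$-invariant. On this space, $\prod_j(T-\delta_j)(T-\delta_j^{-1})$ acts as the characteristic polynomial of $r_\pi(\tau_q)$.
\item We have $\dim\pi_q^{I_q}\le\frac12|\cW_q|\bigl(\dim\pi_q^{K_q}+\dim\pi_q^{K'_q}\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The representation $\pi_q$ is a subquotient of the principal series of a character $\nu=(\nu_j)$ of $(F_q^\times)^{n/2}$ that has $p$-power order on units. As a $\Delta_q$-module, $\pi_q^{I_q^1}$ is its Jacquet module. The base change has cuspidal support $\{\nu_j,(\nu_j^c)^{-1}\}$. This gives the second assertion of (1).

The unitary part of $\mu$ restricts to the quadratic character of $F/F^+$, and $n-1$ is odd. So the values of the $\nu_j^{\pm1}$ on a uniformizer of $F_q^+$ reduce to the \emph{negatives} of the Frobenius eigenvalues of $\bar\rho$. Thus one $\nu_j$ reduces to $-1$, the other values and their inverses are distinct, and none reduces to $1$.

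Consider a Weyl conjugate of $\nu$ and its principal series for a Levi subgroup of semisimple rank one. For $\GL_2(F_q)$, this is reducible only if the ratio of the two characters is $|\cdot|^{\pm1}$. That is excluded modulo $p$. For $\mathrm U(1,1)$, it is reducible only if $\nu_j|_{(F_q^+)^\times}$ is $|\cdot|^{\pm1}$ or the quadratic character of $F_q/F_q^+$. The first case is excluded modulo $p$. In the second, the character is fixed by the reflection.

By transitivity of Jacquet modules, the multiset of exponents of any subquotient is therefore stable under every simple reflection. This proves (1).

For (2), we may assume that $\nu$ is unramified. If its stabilizer is trivial, then the principal series is irreducible by what we have just shown. It has $|\cW_q|$ independent Iwahori-fixed vectors and is spherical for both $K_q$ and $K'_q$. Otherwise the stabilizer has order two, and one $\nu_j$ is the unramified quadratic character. The corresponding principal series of $\mathrm U(1,1)$ is a sum of two representations, one spherical for each class of hyperspecial subgroups. Their inductions have $\frac12|\cW_q|$ exponents each, so they are irreducible, and (2) holds for both.
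\end{proof}

\section{Ultraprimes and patching}\label{s3}

We shall choose auxiliary primes in two rounds, the second depending on a limit taken in the first. In \S\ref{ss:ultra} we recall a formalism suited to this. In \S\ref{ss:patching} we construct the patched Hecke algebras.

\subsection{Galois cohomology}\label{ss:ultra}

Fix a non-principal ultrafilter on the positive integers. An \emph{ultraprime} is a sequence $\fq=(q_i)$ of places of $F^+$ outside $S$ that leaves every finite set. A finite set $Q$ of ultraprimes gives a sequence of finite sets $Q_i$.

Let $\Gamma_Q$ be the ultraproduct of the Galois groups over $F^+$ of the maximal extensions of $F$ unramified outside $S\cup Q_i$. Let $\Gamma'_Q$ be its subgroup of index two corresponding to $F$. For $v\in S\cup Q$, let $\Gamma_v$ be the ultraproduct of the local Galois groups.

A function from a power of one of these groups to a finite set is \emph{internal} if it is the limit of a sequence of continuous functions. A function to a profinite module, or a bounded function to a finite-dimensional $\sE$-vector space, is internal if it is so modulo every open submodule. All representations and cochains are taken to be internal.

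The Jordan--H\"older factors of the finite modules below are fixed Galois modules unramified outside $S$. So their cohomology groups are ultraproducts of finite groups of bounded order. The cohomology of a compact module is the inverse limit of these. Hence Euler characteristic formulas, local and global duality, and obstruction theory hold in their usual form; compare \cite{Swe}. We write $\rH^*_c$ for cohomology with compact support at $S$ only.

Admissibility makes sense for elements of $\Gamma_Q$. An ultraprime is \emph{admissible} if its Frobenius is. Applying the Chebotarev theorem for each $i$, with increasing precision, gives:
\begin{equation}\label{eq:chebotarev}
\parbox{0.85\textwidth}{\itshape Given an admissible $\sigma\in\Gamma_Q$ and finitely many internal functions on $\Gamma_Q$, there is an admissible ultraprime $\fq\notin Q$ on whose Frobenius they take the same values as on $\sigma$.}
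\end{equation}

If $\fq$ is admissible, the norm of $q_i$ tends to $1$ in $\Z_p$. So in all representations below, $\Gamma_\fq$ acts through two \emph{commuting} elements, a Frobenius $\varphi_\fq$ and a tame generator $\tau_\fq$. If $\varphi_\fq-1$ is invertible on a module, then the local cohomology of that module vanishes.

\subsection{Patched Hecke algebras}\label{ss:patching}

Let $Q$ be a finite set of admissible ultraprimes. We consider two situations.
\begin{description}
\item[(I)] Forms on $G_{n_1}$ of type $\psi$ away from $Q_i$, localized at the reduction of $r_1$. Here all members of $Q$ are split.
\item[(II)] Forms on $G_n$ with the weight of $r_1\oplus r_2$ and level $K(p^2N)$ away from $Q_i$, localized at $\bar\rho$.
\end{description}
Let $M_i$ be the module of such $\cO$-valued forms with level $I_q^1$ at each $q\in Q_i$. At each split $q$, we also localize at the maximal ideal of the $U_q$-operators given by a fixed ordering of the residual Frobenius eigenvalues.

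At a split $q$, these eigenvalues are distinct and the norm of $q$ is $1$ modulo $p$. As usual in the Taylor--Wiles method, every local component is then an irreducible principal series. It contributes one line, on which $\Delta_q$ acts by the eigenvalues of inertia in the chosen order.

Put $\Delta_i=\prod_{q\in Q_i}\Delta_q$. Let $\cW$ be the product of the groups $\cW_q$ over the inert members of $Q$; its order is prime to $p$. Since stabilizers are trivial, $M_i$ is free over $\cO[\Delta_i]$. Its rank $d_i$ is the dimension at Iwahori level. In situation (I) it is independent of $i$. In situation (II), Lemma \ref{le:inert}(2) gives
\begin{equation}\label{eq:rank}
d_i\le|\cW|B.
\end{equation}
Indeed, if there are $s$ inert primes, the $2^s$ choices of hyperspecial subgroups cancel the factor $2^{-s}$.

Let $\T_i\subset\End(M_i)$ be the $\cO$-algebra generated by the unramified Hecke operators. It is reduced, and it is generated by the values of a pseudocharacter of $\Gamma_F$. Let $\Lambda=\cO[[\Z_p^e]]$, where $e$ is the number of cyclic factors of $\Delta_i$, with its surjections to the rings $\cO[\Delta_i]$.

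The image of $\Lambda^\cW$ lies in $\T_i$. At split primes this follows from Hensel's lemma, and at inert primes from Lemma \ref{le:inert}(1). The same lemma shows that the characteristic polynomial over $\cO[\Delta_i]$ of any element of $\T_i$ is $\cW$-invariant.

Let $M$ be the inverse limit over $a$ of the ultraproducts of the modules $M_i/\fm_\Lambda^a$. It is a free $\Lambda$-module of rank $d=\lim d_i$. Let $\T$ be the image of $\prod_i\T_i$ in $\End_\Lambda(M)$. It is a complete local ring, topologically generated by the values of an internal pseudocharacter of $\Gamma'_Q$. We say that a representation \emph{occurs in $\T$} if its trace is a specialization of this pseudocharacter.

\begin{lemma}\label{le:patching}\leavevmode
\begin{enumerate}
\item $\T$ is finite and torsion free over $\Lambda^\cW$. Let $x$ be an $\sE$-point of $\T$, and let $Z$ be the quotient of the completed local ring at $x$ by a minimal prime. Then $Z$ is a finite extension, of degree at most $d$, of the completed local ring of $\Lambda^\cW$ at $x$.
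\item Suppose that $r'$ occurs in the algebra of situation \textup{(I)} for $Q$. Let $Q'$ be a finite set of inert admissible ultraprimes. Then $r'\oplus r_2$ occurs in the algebra of situation \textup{(II)} for $Q\cup Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The algebra $\T$ is a submodule of the finite free $\Lambda^\cW$-module $\End_\Lambda(M)$. The trace of each of its elements lies in $\Lambda^\cW$. Both properties persist after completing the base at $x$. Since we are then in characteristic zero, each element of $Z$ satisfies a monic polynomial of degree $d$ over the base. The primitive element theorem gives the bound.

(2) Use a prime for the objects of situation (I). Every eigensystem $r''$ of $\T'_i$ is cuspidal and has the weights of $r_1$. By Lemma \ref{le:descent}(2), $r''\oplus r_2$ descends, and it contributes to $M_i$. As $\T'_i$ is reduced, we get homomorphisms $\T_i\to\T'_i$, and hence a homomorphism $\prod_i\T_i\to\T'$.

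Let $u=(u_i)$ act as zero on $M$. The non-leading coefficients of the characteristic polynomials of the $u_i$ are $\cW$-invariant and tend to zero. By the Cayley--Hamilton theorem, for every $a$ we have $u_i^d\in\fm_{\Lambda^\cW}^a\T_i$ for almost all $i$. So the image of $u$ in $\T'$ is nilpotent. Thus every point of $\T'$ gives a point of $\T$.
\end{proof}

\section{Lifting cohomology classes to characteristic zero}\label{s4}

In this chapter we deform $r_1$ so that most classes in $\rH^1(V)$ lift. In \S\ref{ss:order} we study the order generated by $r_1$. In \S\ref{ss:pairings} we choose split ultraprimes. In \S\ref{ss:family} we construct a smooth automorphic family, and in \S\ref{ss:point} we find the required point on it.

\subsection{The order generated by $r_1$}\label{ss:order}

Let $\fA\subset\Mat_{n_1}(\sE)$ be the $\cO$-span of $r_1(\Gamma_F)$. It is an order, stable under the anti-involution defined by the polarization. So $r_1$ takes values in a smooth group scheme $\fA^\times\rtimes\{1,c\}$ over $\cO$. Let $\fh=\fA/\varpi$ be the Lie algebra of its special fiber, with the adjoint action of $\Gamma_{F^+}$.

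The reduction of $r_1$ is multiplicity free. Hence $\fA$ is a generalized matrix algebra whose three diagonal blocks are full matrix algebras over $\cO$ \cite[Theorem 1.4.4]{BC}. Its semisimple quotient is $\prod_{Y\in\cY}\End(Y)$.

Let $\cN$ be the family of modules $\Hom(X,Y)$ with $X\in\cX$ and $Y\in\cY$. The algebra $\fh$ acts on $\Hom(X,Y)$ through $\End(Y)$. Let $\Gamma_1\subset\Gamma'_Q$ be the common kernel of $\bar\rho$, of $\varepsilon$, and of the homomorphism to $(\fA/\varpi)^\times$.

\begin{lemma}\label{le:restriction}
Let $P$ be $\fh^\vee(1)$, or one of $P_0,P_0^\vee,P_0(1),P_0^\vee(1)$ with $P_0\in\cN$. Then $\rH^0(\Gamma'_Q,P)=0$, and the restriction map $\rH^1(\Gamma'_Q,P)\to\Hom(\Gamma_1,P)$ is injective.
\end{lemma}

\begin{proof}
It suffices to find a central element of $\Gamma'_Q/\Gamma_1$ that acts on $P$ by a scalar other than $1$. Suppose that an element acts trivially on the members of $\cY$ and by scalars on those of $\cX$. Then its prime-to-$p$ part is trivial in $(\fA/\varpi)^\times$, and so it is central.

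Modify $z$ by \eqref{eq:independent} so that it acts trivially on the members of $\cY$. It acts on $\fh^\vee(1)$ by $\omega(z)$. On the modules with $X=W_2$ it acts by $\zeta^{\pm1}$ or $\zeta^{\pm1}\omega(z)$. None of these scalars is $1$, by (R3). The element $czc$ deals with $X=W_2^*$. For the remaining $X$, use a modification of the identity.
\end{proof}

\begin{lemma}\label{le:span}
The invariant subspaces $\fh^\sigma$, for split admissible $\sigma$, span $\fh$.
\end{lemma}

\begin{proof}
Let $\mathfrak e$ be the span of the images of these $\sigma$ in $\fA/\varpi$. Since the image of $\sigma$ lies in $\fh^\sigma$, it suffices to show that $\mathfrak e=\fh$.

Let $H$ be the image in $(\fA/\varpi)^\times$ of the common kernel of $\bar\rho$ and $\varepsilon$. Then $J=\fh\cdot(H-1)$ is a nilpotent two-sided ideal. A suitable modification of the identity is central in $\fh/J$ and has distinct eigenvalues on the three members of $\cY$. So the off-diagonal blocks vanish in $\fh/J$, and $\fh/J=\prod_Y\End(Y)$.

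Modifying an element as in (R4) scales its three components in $\fh/J$ independently. The result is admissible outside a bounded number of hyperplanes of scalars. So (R4) gives $\mathfrak e+J=\fh$. We also have $\mathfrak eH=\mathfrak e$. Substituting the equality $\fh=\mathfrak e+\fh(H-1)$ into itself repeatedly gives $\fh=\mathfrak e$.
\end{proof}

\subsection{Choice of split ultraprimes}\label{ss:pairings}

The members of $\cN$ have no local cohomology at split admissible ultraprimes. So their global cohomology does not change when such ultraprimes are added. We write it as $\rH^*(P)$ or $\rH^*_c(P)$.

\begin{proposition}\label{pr:primes}
There is a finite set $Q$ of split admissible ultraprimes such that
\begin{enumerate}
\item the map $\rH^1(\Gamma_Q,\fh^\vee(1))\to\bigoplus_{\fq\in Q}\rH^1(\Gamma_\fq,\fh^\vee(1))$ is injective;
\item the cup product map
\[\rH^1_c(\Gamma_Q,\fh)\to\bigoplus_{P\in\cN}\Hom\bigl(\rH^1(P),\rH^2_c(P)\bigr)\]
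is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
A class $b$ in the kernel in (1) is unramified at $Q$, so this kernel can only shrink as $Q$ grows. If $b\ne0$, then $b(g)\ne0$ for some $g\in\Gamma_1$, by Lemma \ref{le:restriction}. By Lemma \ref{le:span}, the functional $b(g)$ is non-zero on some $\fh^\sigma$. One of $b(\sigma)$ and $b(g\sigma)=b(g)+b(\sigma)$ is then non-zero on $\fh^\sigma$. So \eqref{eq:chebotarev} gives an ultraprime at which $b$ is non-trivial. After finitely many steps (1) holds, and it holds for all larger sets.

For (2), recall that $\rH^2_c(P)$ is dual to $\rH^1(P^\vee(1))$. Suppose that
\[0\ne\Phi=(\Phi_P)\in\bigoplus_{P\in\cN}\rH^1(P)\otimes\rH^1(P^\vee(1))\]
annihilates the image. It suffices to find one more ultraprime after whose addition it no longer does.

\emph{Step 1: a cochain.} By Shapiro's lemma, write $\Phi=\sum_ib_i\otimes b'_i$, where $b_i$ and $b'_i$ are cocycles of $\Gamma_Q$ with values in the induced modules. Define a bracket with values in $\fh^\vee(1)$ by
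\[\langle\xi,[m,m']\rangle=\langle\xi m,m'\rangle\qquad(\xi\in\fh).\]
The classes $b_i$ have canonical lifts to cohomology with compact support at $Q$. Hence so does $\sum_i[b_i\cup b'_i]$. In degree $2$, this cohomology of $\fh^\vee(1)$ is dual to $\rH^1_c(\Gamma_Q,\fh)$. Our assumption on $\Phi$ therefore says that the class vanishes. Choose a trivialization. Its global part is a $1$-cochain $\gamma$ with
\[g\gamma(g')-\gamma(gg')+\gamma(g)=\sum_i[b_i(g),gb'_i(g')].\]

\emph{Step 2: the effect of a new ultraprime.} Let $\fq$ be split admissible with Frobenius $\sigma$. With compact support at $Q\cup\{\fq\}$, the class $\sum_i[b_i\cup b'_i]$ is the boundary of an unramified class at $\fq$. That class is the difference between $\gamma$ and the local trivialization. Up to sign, its value on $\sigma$ is
\[\Theta(\sigma)=\gamma(\sigma)-\sum_i\bigl[(\sigma-1)^{-1}b_i(\sigma),b'_i(\sigma)\bigr].\]
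By (1) and global duality, every $\xi\in\fh^\sigma$ is the value on $\tau_\fq$ of a class in $\rH^1_c(\Gamma_{Q\cup\{\fq\}},\fh)$. The pairing of such a class with $\Phi$ is $\langle\xi,\Theta(\sigma)\rangle$, up to a unit. By \eqref{eq:chebotarev}, it remains to find a split admissible $\sigma$ for which $\Theta(\sigma)$ is non-zero on $\fh^\sigma$.

For $g,g'\in\Gamma_1$, put
\[\Psi(g,g')=\sum_i\bigl([b_i(g),b'_i(g')]-[b_i(g'),b'_i(g)]\bigr).\]
All the cocycles vanish on the commutator $[g,g']$. The equation for $\gamma$ then gives
\[\Theta([g,g']\sigma)=\Theta(\sigma)\pm\Psi(g,g').\]
By Lemma \ref{le:span}, it suffices to show that $\Psi\ne0$.

\emph{Step 3: non-vanishing of $\Psi$.} The values of $\Psi$ lie in $\bigoplus_Y\End(Y)^\vee$. Choose $P=\Hom(X,Y)$ with $\Phi_P\ne0$, and consider the component $\Psi_Y$. On $\Gamma'_Q$, the module induced from $\Hom(X',Y')$ is $\Hom(X',Y')\oplus\Hom(Y'^*,X'^*)$. So the modules that contribute to $\Psi_Y$ are
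\[\Hom(X',Y),\quad\Hom(Y,X')\qquad(X'\in\cX),\]
together with their Tate duals. They are absolutely irreducible by (R2).

In the displayed list, the only equal labels are those of $V$ and $V^\vee$ when $Y=W_1$, and those of their conjugates when $Y=W_1^*$. By (R3), the members of the list are therefore pairwise non-isomorphic. For the same reason, one member can be isomorphic to the Tate dual of another only if the two are equal and have trivial label.

Let $P'$ run over the distinct isomorphism classes among these modules and their Tate duals. The image of the evaluation map
\[\Gamma_1\to\bigoplus_{P'}\rH^1(P')^\vee\otimes P'\]
spans a submodule of the target. By Schur's lemma and Lemma \ref{le:restriction}, this submodule is the whole target. The function $\Psi_Y$ is the restriction of a bilinear map on the target, so it suffices to show that this bilinear map is non-zero.

Evaluate it on $\lambda\otimes m$ and $\lambda'\otimes m'$, where $m\in P$, $m'\in P^\vee(1)$ and $\Phi_P(\lambda,\lambda')\ne0$. If $P\not\simeq P^\vee(1)$, we get $\Phi_P(\lambda,\lambda')[m,m']$, which is not identically zero. If $P\simeq P^\vee(1)$, we get
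\[\Phi_P(\lambda,\lambda')[m,m']-\Phi_P(\lambda',\lambda)[m',m].\]
Suppose that this vanishes identically. Then the forms $\langle\xi m,m'\rangle$, for $\xi\in\End(Y)$, all have the same symmetry as the one with $\xi=1$. So every $\xi$ is self-adjoint, and $\End(Y)$ is commutative. But $Y$ is $W_1$ or $W_1^*$ in this case, and (R2) gives $m_1\ge2$. This is a contradiction.
\end{proof}

We fix such a set $Q$.

\subsection{A smooth automorphic family}\label{ss:family}

For an Artinian local $\cO$-algebra $R$ with residue field $\kappa$, consider pairs consisting of
\begin{itemize}
\item a homomorphism $r'\colon\Gamma_Q\to(\fA\otimes R)^\times\rtimes\{1,c\}$ that agrees with $r_1$ modulo $\fm_R$;
\item for each $v\in S$, an element of $1+\fA\otimes\fm_R$ that conjugates $r_1|_{\Gamma_v}$ to $r'|_{\Gamma_v}$.
\end{itemize}
Up to conjugation by $1+\fA\otimes\fm_R$, these are classified by a complete local ring $\cD$ with tangent space $\rH^1_c(\Gamma_Q,\fh)$. The representation $r_1$ itself gives an $\cO$-point of $\cD$, which we call the origin.

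\begin{proposition}\label{pr:family}
The ring $\cD$ is a power series ring over $\cO$. Every specialization of its universal representation to a finite extension of $\sE$ occurs in the algebra $\T$ of situation \textup{(I)}.
\end{proposition}

\begin{proof}
Obstructions lie in $\rH^2_c(\Gamma_Q,\fh)$. By Proposition \ref{pr:primes}(1) and duality, this group injects into $\bigoplus_\fq\rH^2(\Gamma_\fq,\fh)$. A local lift at $\fq$ consists of a lift of $\varphi_\fq$ and an element of its centralizer congruent to $1$. Since $\varphi_\fq$ has distinct residual eigenvalues, this centralizer is a torus. So the local obstructions vanish, and $\cD$ is formally smooth.

Let $\widehat R$ classify the polarized deformations of $r_1$, as a representation of $\Gamma_Q$, to Artinian $\sE$-algebras that are de Rham above $p$. We compute its tangent space by the Greenberg--Wiles formula. The global $\rH^0$ terms vanish. By purity, the local terms are as follows:
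\begin{itemize}
\item $0$ at the places of $S$ not above $p$;
\item $[F_v^+:\Q_p]\binom{n_1}2$ at each $v\mid p$;
\item $-\binom{n_1}2$ at each real place;
\item $n_1$ at each $\fq\in Q$.
\end{itemize}
The dual Selmer group consists of classes that are trivial at $Q$. The local cohomology of $\fA^\vee(1)$ at $Q$ is free over $\cO$. So a non-zero such class could be scaled to have non-zero reduction, contradicting Proposition \ref{pr:primes}(1). The tangent space therefore has dimension $n_1|Q|$.

Let $\widehat\T$ be the completed local ring of $\T$ at $r_1$. Since $r_1$ is absolutely irreducible, the pseudocharacter over $\widehat\T$ is the trace of a polarized deformation. We claim that this deformation is de Rham at each $v\mid p$.

Potentially semistable representations of given Hodge and inertial types form a closed subset of the generic fiber of the local pseudodeformation space \cite{Kis,WE}. The rings $\T_i$ are reduced and $\cO$-flat, and only finitely many types occur in them. So the maps from the local pseudodeformation ring to the $\T_i$, and hence to $\T$, factor through the reduced closure of a fixed finite union of such subsets. Now $r_1|_{\Gamma_v}$ is absolutely irreducible, so the framed deformation space is smooth over the pseudodeformation space at this point. The pullback of our reduced subscheme is therefore reduced, and lies in Kisin's potentially semistable locus. This proves the claim.

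We obtain a surjection $\widehat R\to\widehat\T$. By Lemma \ref{le:patching}(1), $\widehat\T$ has dimension $n_1|Q|$. So the surjection is an isomorphism.

Let $\widehat\cD$ be the completion of $\cD[1/p]$ at the origin. The universal representation is constant at $S$, so it gives a map
\[\T\to\widehat\T=\widehat R\to\widehat\cD\]
compatible with traces. The traces lie in the compact subring $\cD\subset\widehat\cD$, and they generate $\T$ topologically. So this map takes values in $\cD$, which proves the proposition.
\end{proof}

\subsection{A point with large cohomology}\label{ss:point}

\begin{proposition}\label{pr:point}
After enlarging $\sE$, there is an $\cO$-point $r_x$ of $\cD$ such that $U=\Hom(r_2,r_x)$ satisfies
\[\dim_\sE\rH^1(\Gamma'_Q,U)\ge r-O(h).\]
\end{proposition}

\begin{proof}
Choose an $\fA$-lattice in $r_1$ and a stable lattice in $r_2$. They give a free $\cD$-module $U_\cD$ with an action of $\Gamma'_Q$, which interpolates the representations $\Hom(r_2,r')$. Modulo $\varpi$, it has a filtration whose graded pieces are deformations over $\cD/\varpi$ of the modules $P\in\cN$, each occurring once.

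Since $\rH^0(P)=0$, the cohomology of the piece for $P$ is computed by a minimal complex
\[\partial_P\colon\rH^1(P)\otimes\cD/\varpi\to\rH^2(P)\otimes\cD/\varpi\]
in degrees $1$ and $2$. The linear part of $\partial_P$ is cup product with the tangent vector. The cohomology of $U_\cD/\varpi$ is computed by a block triangular matrix with diagonal blocks $\partial_P$. This presentation is the sum of a minimal complex and a contractible one. So it lifts to a matrix $\partial$ over $\cD$ that computes the cohomology of $U_\cD$, compatibly with specialization.

Let $\Sha^2(P)$ be the image of $\rH^2_c(P)$ in $\rH^2(P)$. Its codimension is bounded by the local $\rH^2$ at $S$, and so is $O(h)$. Extend a basis of $\Sha^2(P)$ to a basis of $\rH^2(P)$. Call the rows of $\partial$ indexed by the bases of the groups $\Sha^2(P)$ \emph{good}. By Proposition \ref{pr:primes}(2), the entries in the good rows of all the blocks $\partial_P$ form part of a regular system of parameters of $\cD/\varpi$.

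The Euler characteristic formula gives $\dim\rH^1(P)\ge\dim\rH^2(P)$. For each block other than that of $V=\Hom(W_2,W_1)$, select all good rows and equally many columns. Let $f\in\cD$ be the minor of $\partial$ formed by all the selected rows and columns. For a good row $a$ and a column $b$ of the block of $V$, let $f_{ab}$ be the minor obtained by adding that row and that column. By triangularity,
\[f_{ab}\equiv\pm f\cdot(\partial_V)_{ab}\pmod\varpi.\]
Moreover, $f\bmod\varpi$ is a product of generic determinants in parameters other than the $(\partial_V)_{ab}$.

Localize $\cD$ at the prime generated by $\varpi$ and lifts of the $(\partial_V)_{ab}$. There $f$ is a unit, and $\varpi$ and the $f_{ab}$ form a regular system of parameters. Hence the ring $(\cD/(f_{ab}))[1/\varpi f]$ is non-zero. So there is a point $x$ over a finite extension of $\cO$ at which all $f_{ab}$ vanish and $f$ does not.

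At $x$, each of the $r$ columns of the block of $V$ can be corrected by the selected columns so that it vanishes in all good rows. There are only $O(h)$ other rows. So the kernel of $\partial(x)$ has dimension at least $r-O(h)$.
\end{proof}

\section{Bounding Selmer groups}\label{s5}

In \S\ref{ss:choice} we choose inert ultraprimes adapted to $r_x\oplus r_2$. In \S\ref{ss:proof} we prove Theorem \ref{th:main}. In \S\ref{ss:application} we deduce Theorems \ref{th:triple} and \ref{th:curve}.

\subsection{Choice of inert ultraprimes}\label{ss:choice}

Put $\varrho=r_x\oplus r_2$. Write its adjoint representation as $\fg=\fg^+\oplus\fg^-$, the sum of the block diagonal and off-diagonal parts. The self-dual $\Gamma_Q$-module $\fg^-$ is induced from $U$.

The representations $r_x$ and $r_1$ are isomorphic at the places above $p$. So $U$ is absolutely irreducible, by Proposition \ref{pr:blocks}. Comparing labels shows that $U\not\simeq U^\vee\simeq U^c$. Hence $\fg^-$ is absolutely irreducible.

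Let $\Sha^1\subset\rH^1(\Gamma_Q,\fg^-(1))$ be the space of classes that are trivial at $S$, and let $s$ be its dimension. The module $\fg^-$ has no local cohomology at $Q$. Proposition \ref{pr:point}, the Euler characteristic formula and global duality give
\begin{equation}\label{eq:s}
s\ge r-O(h).
\end{equation}

Let $\sigma$ be inert admissible. Each of $r_x(\sigma^2)$ and $r_2(\sigma^2)$ fixes exactly one line. These two lines are orthogonal and non-isotropic for the bilinear form defined by $\varrho(\sigma)$. Therefore $(\fg^-)^\sigma$ is one-dimensional. It is the Lie algebra of the orthogonal group of the plane that they span.

\begin{lemma}\label{le:unramified}
There is a set $Q'$ of $s$ inert admissible ultraprimes such that every class in $\rH^1(\Gamma_{Q\cup Q'},\fg^-)$ is unramified at $Q'$.
\end{lemma}

\begin{proof}
Let $\Gamma_2\subset\Gamma_Q$ be the common kernel of $\varrho$ and $\varepsilon$. The quotient $\Gamma_Q/\Gamma_2$ is a compact $p$-adic Lie group. Its Lie algebra is reductive and acts semisimply on $\fg^-(1)$. It has no invariants there: otherwise, by irreducibility, $\fg^-(1)$ would have finite image, whereas its determinant has infinite order. So the Lie algebra cohomology vanishes, and $\rH^1(\Gamma_Q/\Gamma_2,\fg^-(1))=0$ by Lazard's comparison theorem.

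Let $0\ne b'\in\Sha^1$. Then $b'(\Gamma_2)\ne0$, so it spans $\fg^-(1)$. Fix an inert admissible $\sigma$. For a suitable $g\in\Gamma_2$, the element $b'(g\sigma)=b'(g)+b'(\sigma)$ is not in the hyperplane $(\sigma-1)\fg^-(1)$. By \eqref{eq:chebotarev}, $b'$ is non-trivial at some inert admissible ultraprime.

Repeating this $s$ times, we find $Q'$ such that $\Sha^1$ maps isomorphically onto the sum of the $s$ lines $\rH^1_{\mathrm{unr}}(\Gamma_\fq,\fg^-(1))$. Let $b\in\rH^1(\Gamma_{Q\cup Q'},\fg^-)$. The reciprocity law gives
\[\sum_{\fq\in Q'}\langle b,b'\rangle_\fq=0\qquad\text{for all }b'\in\Sha^1.\]
By local duality, $b$ is unramified at $Q'$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{ss:proof}

We may assume that $s\ge1$. Let $\T$ be the algebra of situation (II) for $Q\cup Q'$. By Proposition \ref{pr:family} and Lemma \ref{le:patching}(2), $\varrho$ occurs in $\T$. Let $Z$ be the quotient of the completed local ring of $\T$ at $\varrho$ by a minimal prime.

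Since $\varrho$ is unramified at $Q'$, it determines a $\cW$-fixed point of $\Lambda$. Let $\widehat\Lambda$ be the completed local ring there. It is a power series ring over $\sE$. By Lemma \ref{le:patching}(1) and \eqref{eq:rank},
\begin{equation}\label{eq:upper}
[Z:\widehat\Lambda^\cW]\le|\cW|B.
\end{equation}

\begin{lemma}\label{le:cover}
There is a local domain $Z'\supset Z$, finite of degree at most $2$ and with residue field $\sE$, over which the pseudocharacter is the trace of a polarized deformation $\widetilde\varrho$ of $\varrho$.
\end{lemma}

\begin{proof}
Suppose first that the pseudocharacter over $Z$ is a sum of deformations of the traces of $r_x$ and $r_2$. Both summands are then polarized. Let $\fq\in Q'$. In each summand, $\tau_\fq$ preserves a non-degenerate form on the eigenline of $\varphi_\fq^2$ with eigenvalue congruent to $1$. So it acts trivially on that line. Its characteristic polynomial thus vanishes at $1$. But by Lemma \ref{le:inert}(1), that value is the non-zero element $\prod_j(1-\delta_j)(1-\delta_j^{-1})$ of $\widehat\Lambda^\cW\subset Z$. So this case does not arise.

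By \cite[Theorem 1.4.4 and Proposition 1.5.1]{BC}, the pseudocharacter is therefore the trace of a representation over $\Frac Z$ whose image spans an algebra
\[\begin{pmatrix}\Mat_{n_1}(Z)&\Mat_{n_1\times n_2}(\mathfrak b)\\ \Mat_{n_2\times n_1}(\mathfrak c)&\Mat_{n_2}(Z)\end{pmatrix}.\]
Here $\mathfrak b$ and $\mathfrak c$ are non-zero fractional ideals with $\mathfrak{bc}\subset\fm_Z$. By \cite[Lemma 1.8.2]{BC}, we may assume that the two diagonal idempotents are fixed by the anti-involution induced by $g\mapsto cg^{-1}c$.

This anti-involution is the adjoint with respect to a matrix $\diag(J_1,\lambda J_2)$, where $\lambda\in(\Frac Z)^\times$ and $J_i\in\GL_{n_i}(Z)$. We can scale the $J_i$ to lift the polarizations of $r_x$ and $r_2$; they are then symmetric. Rescale the second block by $\sqrt\lambda$. The matrix becomes $\diag(J_1,J_2)$. The two off-diagonal modules are exchanged by the adjoint, so they become a single module $\mathfrak a$, with $\mathfrak a^2=\mathfrak{bc}\subset\fm_Z$. Take $Z'=Z+\mathfrak a$.

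The matrix entries of $\widetilde\varrho(g)$ are determined $Z$-linearly by finitely many traces of translates of $g$. By the Artin--Rees lemma, they are internal modulo every power of $\fm_{Z'}$.
\end{proof}

Let $\fq\in Q'$. The eigenvalues of $\widetilde\varrho(\varphi_\fq^2)$ decompose $(Z')^n$ into $n/2-1$ pairs of dual lines and one plane. The element $\widetilde\varrho(\tau_\fq)$ commutes with $\widetilde\varrho(\varphi_\fq)$. So it preserves this decomposition and the bilinear form defined by $\widetilde\varrho(\varphi_\fq)$.

On the plane, the symmetric part of that form is non-degenerate, and it is split if $\sE$ is large enough. Thus $\widetilde\varrho(\tau_\fq)$ has eigenvalues $t_{\fq,j}^{\pm1}\in1+\fm_{Z'}$ for $1\le j\le n/2$. We let $j=1$ correspond to the plane.

Send $\delta_j$ to $t_{\fq,j}$, and keep the given action at the split ultraprimes. By Lemma \ref{le:inert}(1), this extends the inclusion $\widehat\Lambda^\cW\subset Z$ to a finite homomorphism $\widehat\Lambda\to Z'$. It is injective because the dimensions agree. Since $[\widehat\Lambda:\widehat\Lambda^\cW]=|\cW|$, the inequality \eqref{eq:upper} gives
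\begin{equation}\label{eq:degree}
[Z':\widehat\Lambda]\le2B.
\end{equation}

We claim that $t_{\fq,1}-1\in\fm_{Z'}^2$. A homomorphism from $Z'$ to the dual numbers over $\sE$ gives a cocycle $b$ of $\Gamma_{Q\cup Q'}$ with values in $\fg$. The restriction of $b(\tau_\fq)\in\fg^{\varphi_\fq}$ to the plane is its component in $\fg^-$. This component vanishes by Lemma \ref{le:unramified}. So every such homomorphism sends $t_{\fq,1}$ to $1$, which proves the claim.

Thus $s$ members of a regular system of parameters of $\widehat\Lambda$ lie in $\fm_{Z'}^2$. The degree $[Z':\widehat\Lambda]$ is the multiplicity of this system of parameters in $Z'$. In a Noetherian local ring, a system of parameters $y_i\in\fm^{a_i}$ has multiplicity at least $\prod_ia_i$ \cite[Theorem 14.9]{Mat}. Together with \eqref{eq:degree}, this gives
\[2^s\le2B.\]
By \eqref{eq:mass} and \eqref{eq:s}, we conclude that $r=O(h)$. This proves Theorem \ref{th:main}.\qed

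\subsection{Application to elliptic curves}\label{ss:application}

In Theorems \ref{th:triple} and \ref{th:curve}, finitely many primes can be absorbed into the constant. We may also pass to a fixed finite extension of the ground field, since restriction is injective for large $p$. It therefore suffices to verify Assumption \ref{as:r} for large $p$, with $F$ and $N$ fixed and $|k|\le p^2$.

We use the following form of Serre's theorem \cite{Ser}, combined with Faltings' isogeny theorem. Consider finitely many elliptic curves without complex multiplication, no two of which are geometrically isogenous. For large $p$, the Galois image on their $p$-torsion consists of all tuples with equal determinants.

\subsubsection{Proof of Theorem \ref{th:triple}}

Over the real quadratic field, $(\mathsf M_{E,A})_p$ is the tensor product of the Tate modules of $E$, of $A$ and of the conjugate of $A$, twisted by $-1$. The rank of the $\rH^1$ of a lattice is at most the dimension of the $\rH^1$ of its reduction. So the first assertion follows from the second.

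By potential modularity \cite{BLGGT}, we may assume that the $E_i$ are modular over $L$. Geometrically isogenous curves without complex multiplication are isogenous up to a quadratic twist. So for large $p$, after renumbering, the module in question is a direct sum of modules $\rho_1\otimes\rho_2^\vee$ with $(\rho_1,\rho_2^\vee)$ among
\begin{gather*}
(E_1[p],\,E_2[p]\otimes E_3[p]\otimes\nu),\qquad(E_1[p],\,\Sym^2E_2[p]\otimes\nu),\\
(\Sym^3E_1[p],\,\nu),\qquad(E_1[p],\,\nu).
\end{gather*}
In each pair the curves that appear are pairwise geometrically non-isogenous. The character $\nu$ is a fixed power of $\omega$ times a fixed character of order at most two. Let $F$ be the compositum of $L$ with an imaginary quadratic field that is ramified at a prime where $L$, the curves and these quadratic characters are unramified.

For symmetric squares and cubes, (R1) follows from \cite{GJ,KS} and quadratic base change. For $E_2[p]\otimes E_3[p]$, multiply the Hilbert modular form of $E_3$ by a lift of a power of the Hasse invariant. This gives a congruent eigenform of the same level and of parallel weight greater than $2$. Its Rankin--Selberg product with the form of $E_2$ is cuspidal on $\GL_4$ by \cite{Ram}, and it is regular algebraic up to a twist. So (R1) holds in this case too.

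The product of the groups $\SL_2(\F_p)$ is perfect, so it is the image of a subgroup of $\Gamma_{F(\mu_p)}$ on which $\nu$ is trivial. This gives (R2).

For (R3), take an element that acts on all the curves by a generator of $\F_p^\times$, and let $z$ be its square. If $z$ acts by $a$, then $\omega(z)=a^2$ and $\zeta=a^w$ for a fixed odd integer $w$. So (R3) holds for large $p$.

The weights of the diagonal torus of $\prod\SL_2$ on $\rho_1\oplus\rho_2$ are distinct. So the elements whose square has distinct eigenvalues form the complement of a hypersurface of bounded degree. For large $p$ they span $\End(\rho_1)$. Since the $\rho_i$ extend to $\Gamma_L$, this gives (R4). By the choice of $F$, the same elements are images of elements of $\Gamma_{L(\mu_p)}\setminus\Gamma_F$. This gives (R5).\qed

\subsubsection{Proof of Theorem \ref{th:curve}}

The group $\Sel_p(E/L)$ is contained in $\rH^1(\Gamma_{L,pN},E[p])$ for a fixed $N$.

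Suppose first that $E$ has no complex multiplication. By \cite{ACC}, it becomes modular over an imaginary CM field $F\supset L$. Take $\rho_1=E[p]$ and let $\rho_2$ be trivial. Either $E$ and $E^c$ are geometrically non-isogenous, or $\rho_1^c$ is a quadratic twist of $\rho_1$. In both cases (R1)--(R4) follow as above.

For (R5), choose $\sigma_0\in\Gamma_{F^+(\mu_p)}\setminus\Gamma_F$. For $g\in\Gamma_{F(\mu_p)}$, we have
\[\rho_1\bigl((g\sigma_0)^2\bigr)=\rho_1(g)\,\rho_1(\sigma_0g\sigma_0^{-1})\,\rho_1(\sigma_0^2)\in\SL_2(\F_p).\]
In the first case this element is arbitrary. In the second case, conjugation by $\sigma_0$ is induced up to sign by a matrix $J$, and $\rho_1(\sigma_0^2)$ is a scalar multiple of $J^2$. The element is then a scalar multiple of $(\rho_1(g)J)^2$. In both cases its two eigenvalues are distinct for a suitable $g$. Their product is $1$, so neither equals $1$. This proves (R5).

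Now suppose that $E$ has complex multiplication, and let $F$ be the compositum of $L$ with its field of endomorphisms. Over $k=\F_{p^2}$, the module $E[p]$ is the sum of the reductions of two algebraic Hecke characters. Let $\rho_1$ be either of them, and let $\rho_2$ be trivial. The Galois image has bounded index in a Cartan subgroup. This gives (R2), (R3) and (R4) for large $p$.

The composite of $\rho_1$ with the transfer from $\Gamma_{F^+}$ is $\omega\xi$, where $\xi$ is the reduction of a fixed character of finite order. The transfer of $c$ is trivial, so $\xi(c)=-1$. Choose $g$ in an inertia group above $p$ with $\omega(g)=-1$, and put $\sigma=cg$. Then $\sigma\in\Gamma_{F^+(\mu_p)}\setminus\Gamma_F$ and $\rho_1(\sigma^2)=(\omega\xi)(\sigma)=-1$. This proves (R5).\qed

\end{document}
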